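\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique continuation for nonlocal operators]{Unique continuation for nonlocal operators with analytic kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

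\begin{abstract}
Let $L$ be a nonlocal operator on $\R^d$ whose kernel is comparable to $|x-y|^{-d-\alpha(x)}$ near the diagonal, is real analytic, and continues analytically in the distance $|x-y|$ to a sector of half-opening larger than $\pi/2$. We prove that if $u$ and $Lu$ vanish in an open set, then $u$ vanishes in $\R^d$. No symmetry, homogeneity or translation invariance is required, and the order may vary. We also prove a logarithmic stability estimate whose exponent is optimal for every such kernel. The angle $\pi/2$ is sharp, and analyticity cannot be replaced by smoothness. The proof uses no extension problem. It rests on factorial bounds for moments of the kernel, obtained by rotating contours of integration.

For symmetric kernels of constant order, we deduce lower bounds for eigenfunctions, uniqueness in the nonlocal Calder\'on problem and, when the order exceeds one, null controllability of the parabolic equation in any bounded open set.
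\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the unique continuation property
\begin{equation}\label{ucp}
u=Lu=0\ \text{ in a nonempty open set}\quad\Longrightarrow\quad u\equiv0\ \text{ in }\R^d
\end{equation}
for integro-differential operators $L$. We prove \eqref{ucp} under an analyticity condition on the kernel, for anisotropic and nonsymmetric operators with variable coefficients and variable order. We also find the exact stability exponent, and we show that two natural weakenings of the condition make \eqref{ucp} false. These results have consequences for inverse problems and control.

We begin with what is known. For the fractional Laplacian, \eqref{ucp} goes back to M.~Riesz \cite{Ri}, who used the Kelvin transform. Since \cite{SG} it has also been called antilocality. It is dual to the approximation theorem of Dipierro, Savin and Valdinoci \cite{DSV}, and it underlies the solution of the fractional Calder\'on problem by Ghosh, Salo and Uhlmann \cite{GSU}. Most modern proofs use the extension of Caffarelli and Silvestre \cite{CS}. That method also gives strong unique continuation \cite{FF,Ru}, applies to fractional powers of second order operators \cite{GLX}, and yields logarithmic stability with an unspecified exponent \cite{RS1,RS2}. For recent work on fractional Schr\"odinger operators and the fractional $p$-Laplacian, see \cite{Pr,Gr}.

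A general integro-differential operator has neither a Kelvin transform nor a known extension problem. Its regularity theory is well developed \cite{FR}, but \eqref{ucp} is usually taken as a hypothesis, as in \cite{RZ}. The closest earlier result is that of Liess \cite{Li}. He proved antilocality for complex powers of elliptic operators with analytic coefficients, and related it to the failure of the transmission property. His approach is qualitative and concerns classical symbols of a fixed order. It may well cover symmetric stable operators with analytic kernels, and we claim no priority for \eqref{ucp} in that case. Stable generators on the line and directional versions of \eqref{ucp} are studied in \cite{Is,CGR}, and stability estimates for certain model operators are given in \cite{GR}. To our knowledge, \eqref{ucp} has been open in dimension $d\ge2$ for general nonsymmetric stable operators with analytic kernels and for operators of variable order. We also know of no stability estimate for general anisotropic stable operators.

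Our starting point is an idea of Dong, Zeng and Zhang \cite[Lemma 3.1]{DZZ}. To prove analyticity of the fractional heat kernel, they rotate the rays of integration in $\int e^{-t|\xi|^\alpha}e^{ix\cdot\xi}\xi^\beta\,d\xi$ by a small angle. Oscillation becomes decay, and the moments of order $k$ obey bounds of the form $C^kk^k$. We apply the rotation to the kernel instead of the symbol, and we rotate by more than $\pi/2$, so that a \emph{growing} exponential $e^{\lambda z_d}$ becomes a decaying one. The resulting factorial bounds allow us to invert the transpose of $L$ at an imaginary frequency, up to an exponentially small error.

We turn to the precise statements. The operators we have in mind are
\[
Lu(x)=\int_{\R^d}\big(u(x+z)-u(x)-1_{|z|<1}\,z\cdot\nabla u(x)\big)K(x,x+z)\,dz ,
\]
their principal value versions, and their sums with local operators. If $u$ vanishes near $x$, all of them reduce to
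\begin{equation}\label{L}
Lu(x)=\int_{\R^d}K(x,y)u(y)\,dy .
\end{equation}
Until Section \ref{sec5}, this is the only formula for $L$ that we use.

\begin{definition}
Let $\alpha:\R^d\to[0,\infty)$ be real analytic, and let $w$ be a positive continuous function on $\R^d$. A real function $K(x,y)$, $x\ne y$, is an \emph{admissible kernel} of order $\alpha$ if it satisfies the following conditions.

Condition (1): $K$ is real analytic off the diagonal, and for each $R>0$ there is $M$ such that, for all multi-indices $\beta$,
\[
|\partial_x^\beta K(x,y)|\le M^{|\beta|+1}\beta!\,w(y),\qquad |x|\le R,\quad |y|\ge R+1 .
\]

Condition (2): For each $R>0$ there is $\delta\in(0,1/10)$ such that
\[
\kappa(x,r,\theta):=r^{d+\alpha(x)}K(x,x+r\theta),\qquad x\in\R^d,\ r>0,\ \theta\in\R^d\setminus\{0\},
\]
extends holomorphically to the subset of $\CC^d\times\CC\times\CC^d$ given by
\begin{equation}\label{sector}
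\dist(x,B_R)<\delta,\qquad 0<|r|<\delta,\quad|\arg r|<\frac\pi2+\delta,\qquad\dist(\theta,\Sp^{d-1})<\delta ,
\end{equation}
with $|\kappa|\le1/\delta$ on this set and $\kappa\ge\delta$ at its real points.
\end{definition}

\begin{remark}
If $\kappa_0$ is positive and real analytic on $\R^d\times\Sp^{d-1}$, then
\[
K(x,x+z)=\kappa_0(x,z/|z|)\,|z|^{-d-\alpha(x)}
\]
is admissible. One can take $w=(1+|y|)^{-d-\alpha_*}$, where $\alpha_*=\alpha$ if $\alpha$ is constant, and $\alpha_*<\inf\alpha$ in general. This includes every stable generator with a positive analytic spherical density, symmetric or not. Finite sums of such kernels with constant orders are admissible. So are their products with $e^{-|z|}$, or with $2+\sin\log|z|$. In the last case the kernel has no homogeneous leading part.
\end{remark}

We write $\|u\|_w=\int_{\R^d}|u|w$. The first theorem is \eqref{ucp}.

\begin{theorem}\label{thm1}
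Let $K$ be admissible and $\|u\|_w<\infty$. If $u=0$ and $Lu=0$ in a nonempty open set, then $u=0$ almost everywhere in $\R^d$.
\end{theorem}

In particular, a nonzero solution of $Lu=Vu$ cannot vanish in an open set where the equation holds, whatever the potential $V$. The second theorem is quantitative.

\begin{theorem}\label{thm2}
Let $K$ be admissible. Let $\omega$ be open, $B\Subset\omega$ a ball, and $U\Subset U'$ bounded open sets. Let $m\ge0$, $\sigma_1\ge0$ and $\sigma_0<\sigma_1$. There is a constant $C$ such that the following holds for every $u$ that vanishes in $\omega$ and has $E:=\|u\|_{H^{\sigma_1}(U')}+\|u\|_w<\infty$.

(a) For all $\mu\ge1$,
\begin{equation}\label{stab}
\|u\|_{H^{\sigma_0}(U)}\le e^{C\mu}\|Lu\|_{H^{-m}(B)}+C\mu^{-(\sigma_1-\sigma_0)}E .
\end{equation}

(b) If $E\le1$ and $\|Lu\|_{H^{-m}(B)}\le\varepsilon$ with $0<\varepsilon\le1/2$, then
\begin{equation}\label{log}
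\|u\|_{H^{\sigma_0}(U)}\le C|\log\varepsilon|^{-(\sigma_1-\sigma_0)} .
\end{equation}
\end{theorem}

The third theorem shows in what sense these results are sharp.

\begin{theorem}\label{thm3}
(a) Let $d\ge1$ and $\alpha\in(0,2)$. There is a positive kernel, depending only on $|x-y|$, for which \eqref{ucp} fails with $u\in C_c^\infty(\R^d)$, although it satisfies Condition (1), and satisfies Condition (2) with $\pi/2+\delta$ replaced by any angle less than $\pi/2$.

(b) Let $d\ge2$ and $\alpha\in(0,2)$. There is a positive even $\kappa_0\in C^\infty(\Sp^{d-1})$ such that \eqref{ucp} fails for the kernel $\kappa_0(z/|z|)|z|^{-d-\alpha}$.

(c) Let $K$ be any admissible kernel, and suppose that $U\setminus\overline\omega\ne\emptyset$. If \eqref{stab} holds with a function $\Theta(\mu)$ in place of $e^{C\mu}$, then $\Theta(\mu)\ge e^{c\mu}$ for some $c>0$ and all large $\mu$. The exponent $\sigma_1-\sigma_0$ in \eqref{log} cannot be increased.
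\end{theorem}

\begin{remark}
We do not treat strong unique continuation, in which $u$ is only assumed to vanish to infinite order at a point.
\end{remark}

Section \ref{sec2} contains the contour rotation, the moment bounds and the approximate inverse. In Section \ref{sec3} we use them to carry smallness across a sphere, and we prove Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section \ref{sec4}. The applications are in Section \ref{sec5}.

We use the following notation.
\begin{itemize}
\item $B_r(x)$ is an open ball in $\R^d$, and $B_r=B_r(0)$. We write $y=(y',y_d)$ and $|y|_\infty=\max_j|y_j|$. When $d=1$ the variable $y'$ is absent, and integration in $y'$ is omitted.
\item For complex vectors, $y\cdot z=\sum y_jz_j$. Powers and logarithms are principal values.
\item $H^\sigma(U)$ is the space of restrictions to $U$ of elements of $H^\sigma(\R^d)$.
\end{itemize}
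The letters $C$ and $c$ denote positive constants whose values may change.

\section{Kernel estimates by contour rotation}\label{sec2}

This section studies the kernel near one point of a sphere. We choose coordinates in Subsection \ref{ss21}, estimate the moments of the kernel in Subsection \ref{ss22}, and invert the resulting operator in Subsection \ref{ss23}.

By Condition (1) and compactness, for all $R',\eta>0$ there is $M$ such that
\begin{align}
|\partial_x^\beta K(x,y)|&\le M^{|\beta|+1}\beta!\,w(y)&&\text{if }|x|\le R',\ |x-y|\ge\eta,\label{anx}\\
|\partial_y^\beta K(x,y)|&\le M^{|\beta|+1}\beta!&&\text{if }|x|,|y|\le R',\ |x-y|\ge\eta.\label{any}
\end{align}
Fix $r_0>0$, $R\ge4r_0$, and a point $x_*$ with $3r_0\le|x_*|\le R$. A constant is \emph{structural} if it depends only on $d,K,\alpha,w,r_0,R$, and so not on $x_*$. All constants in this section are structural. With $\delta$ from Condition (2), put
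\[
S_t=\Big\{s\in\CC:0<|s|<t,\ |\arg s|<\frac\pi2+\delta\Big\},\qquad\varphi=\frac{\pi+\delta}2,\qquad\gamma=-\cos\varphi>0 .
\]
Let $\cC_t$ be the arc of the circle $|s|=t$ that runs from $te^{-i\varphi}$ through $t$ to $te^{i\varphi}$. Its chord lies on the line $\re s=-\gamma t$.

\subsection{Local coordinates}\label{ss21}
As in the proof of Holmgren's theorem, we bend the sphere so that its exterior becomes strictly convex. Choose an orthogonal matrix $Q$ with $Qe_d=x_*/|x_*|$, and set
\[
\Phi(y)=x_*+Q\big(y',\,y_d-(1+r_0^{-1})\,y'\cdot y'\big),\qquad a=\alpha\circ\Phi .
\]
The map $\Phi$ preserves Lebesgue measure. Both $\Phi$ and $\Phi^{-1}$ are polynomial maps with structurally bounded coefficients.

\begin{lemma}\label{coord}
There is $\delta_0\in(0,\delta]$ such that the following holds with $\cB=\{y\in\CC^d:|y|<\delta_0\}$.

(a) If $y\in\cB$ is real and $y_d<|y'|^2$, then $|\Phi(y)|<|x_*|$.

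(b) The function $a$ is holomorphic in $\cB$, with $|a|\le C$ and $\re a\ge-1/2$.

(c) There is a holomorphic function $b$ on $\cB\times S_{\delta_0}\times\{\dist(\theta,\Sp^{d-1})<\delta_0\}$ with $|b|\le C$, such that at real points $b\ge c$ and
\begin{equation}\label{b}
K(\Phi(y-r\theta),\Phi(y))=r^{-d-a(y)}b(y,r,\theta).
\end{equation}
\end{lemma}

\begin{proof}
In (a), let $t=y_d-(1+r_0^{-1})|y'|^2$. For small $\delta_0$ we have $-r_0\le t<-|y'|^2/r_0$. Hence
\[
|\Phi(y)|^2-|x_*|^2=|y'|^2+t(2|x_*|+t)\le|y'|^2+tr_0<0 .
\]
Part (b) holds because $\alpha$ is analytic and nonnegative. For (c), note that $\Phi(y)-\Phi(y-r\theta)=r\tilde\theta$, where
\[
\tilde\theta=Q\big(\theta',\,\theta_d-(1+r_0^{-1})(2y'-r\theta')\cdot\theta'\big).
\]
Thus \eqref{b} holds with $b=r^{a(y)-a(y-r\theta)}\kappa(\Phi(y-r\theta),r,\tilde\theta)$. For small $\delta_0$ the argument of $\kappa$ lies in the set \eqref{sector}. The first factor has modulus between $1/2$ and $2$, since $|a(y)-a(y-r\theta)|\le C|r|$.
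\end{proof}

Set
\[
N=2/\delta_0,\qquad\rho_0=\delta_0/4,\qquad t_0=\rho_0/(2N).
\]
For $y\in\cB$ and real $z$ with $0<|z|<\delta_0$, let $J(y,z)=|z|^{-d-a(y)}b(y,|z|,z/|z|)$. For real $y$ this is $K(\Phi(y-z),\Phi(y))$. Therefore
\begin{equation}\label{J}
J(y,r\theta)=r^{-d-a(y)}b(y,r,\theta)
\end{equation}
for all real $y,r,\theta$ for which both sides are defined. By analytic continuation, \eqref{J} also holds for complex $y$. Taking $r=|z'|$, we see that for real $z'$ with $0<|z'|\le3\rho_0$,
\begin{equation}\label{lateral}
\begin{gathered}
s\mapsto J(y,(z',s))\ \text{ extends holomorphically to }|s|<|z'|/N,\\
\text{with }\ |J(y,(z',s))|\le C|z'|^{-d-\re a(y)} .
\end{gathered}
\end{equation}

\subsection{Moments of the kernel}\label{ss22}
For a multi-index $\beta$, and for $0<\rho\le\rho_0$, $0<s<\rho/N$ and $y\in\cB$, define
\[
m_\beta(\rho,s,y)=\int_{|z'|<\rho}J(y,(z',s))\,(z',s)^\beta\,dz' .
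\]
In general the integrand does not continue to $s\in S_{\rho/N}$. The integral does, because the rays in $z'$ can be rotated together with $s$.

\begin{lemma}\label{rot}
(a) The function $m_\beta(\rho,\cdot,\cdot)$ extends holomorphically to $S_{\rho/N}\times\cB$, and
\[
|m_\beta(\rho,s,y)|\le C\rho^{|\beta|}|s|^{-1-\re a(y)} .
\]
(b) If $2\rho\le\rho_0$, then $m_\beta(2\rho,s,y)-m_\beta(\rho,s,y)$ extends holomorphically to the disc $|s|<\rho/N$, where it is bounded by $C(2\rho)^{|\beta|}\rho^{-1-\re a(y)}$.
\end{lemma}

\begin{proof}
For $d=1$ we have $m_\beta=s^{\beta-1-a(y)}b(y,s,1)$, and both claims are clear. Let $d\ge2$. Part (b) follows by integrating \eqref{lateral} over $\rho\le|z'|<2\rho$.

For (a), let $s$ be real and split the integral at $|z'|=Ns$. Put $z'=s\xi$ in the inner part, and $z'=\sigma\nu$ with $|\nu|=1$ in the outer part. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, formula \eqref{J} gives $m_\beta=I_1+I_2$, where
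\begin{align*}
I_1&=s^{-1-a(y)}\int_{|\xi|<N}\langle\xi\rangle^{-d-a(y)}\,b\Big(y,s\langle\xi\rangle,\frac{(\xi,1)}{\langle\xi\rangle}\Big)(s\xi,s)^\beta\,d\xi,\\
I_2&=\int_{\Sp^{d-2}}\int_{Ns}^{\rho}\sigma^{-2-a(y)}\,b\big(y,\sigma,(\nu,s/\sigma)\big)(\sigma\nu,s)^\beta\,d\sigma\,d\nu .
\end{align*}
Now let $s\in S_{\rho/N}$. Then $s\langle\xi\rangle\in S_{\delta_0}$, and each coordinate of $(s\xi,s)$ has modulus at most $\rho$. So $I_1$ is holomorphic and satisfies the stated bound.

The integrand of $I_2$ is holomorphic in the simply connected region $\{\sigma\in S_{\delta_0}:|\sigma|>N|s|/2\}$. Integrating along the path $\sigma=(Ns)^{1-\tau}\rho^\tau$, $0\le\tau\le1$, shows that $I_2$ is holomorphic in $(s,y)$. To estimate it, use instead the arc from $Ns$ to $N|s|$, followed by the segment $[N|s|,\rho]$. Since $\re a\ge-1/2$, each part contributes at most $C\rho^{|\beta|}|s|^{-1-\re a(y)}$.
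\end{proof}

For $0<t\le t_0$ and $\lambda>0$ define
\begin{equation}\label{pq}
\begin{aligned}
q_\beta(t,\lambda,y)&=\frac1{2\pi i}\int_{\cC_t}e^{\lambda s}m_\beta(2Nt,s,y)\,ds,\\
p_\beta(\lambda,y)&=\lambda^{-a(y)}q_\beta(t_0,\lambda,y).
\end{aligned}
\end{equation}
These functions are holomorphic in $y\in\cB$. The next lemma is the counterpart of \cite[Lemma 3.1]{DZZ}.

\begin{lemma}\label{mom}
For $\lambda\ge1/t_0$, $y\in\cB$ and $|\beta|=k$,
\[
|p_\beta(\lambda,y)|\le C^{k+1}k!\,\lambda^{-k}.
\]
\end{lemma}

\begin{proof}
We omit $\lambda$ and $y$ from the notation. Let $2t\le t_0$. In the integral for $q_\beta(2t)$, deform $\cC_{2t}$ into $\cC_t$ and two segments on the rays $\arg s=\pm\varphi$. After subtracting $q_\beta(t)$, the integrand on $\cC_t$ is $e^{\lambda s}(m_\beta(4Nt,s)-m_\beta(2Nt,s))$. By Lemma \ref{rot}(b), we may then replace $\cC_t$ by its chord. On all three segments $\re s\le-\gamma t$, so
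\[
|q_\beta(2t)-q_\beta(t)|\le C(4Nt)^kt^{-\re a}e^{-\gamma\lambda t}.
\]
Let $\tau_j=2^{-j}t_0$, and choose $j_0\ge0$ with $1/2<\lambda\tau_{j_0}\le1$. Lemma \ref{rot}(a) gives $|q_\beta(\tau_{j_0})|\le C(2N/\lambda)^k\lambda^{\re a}$. Summing the differences, we obtain
\[
|p_\beta|\le C\Big(\frac{4N}\lambda\Big)^k\Big(1+\sum_{j=1}^{j_0}(\lambda\tau_j)^{k-\re a}e^{-\gamma\lambda\tau_j}\Big).
\]
Finally, $x^ke^{-\gamma x/2}\le(2/\gamma)^kk!$ for $x>0$, and the sum of $x^{-\re a}e^{-\gamma x/2}$ over a dyadic sequence in $(1/2,\infty)$ is at most $C$.
\end{proof}

We also need a lower bound for $p_0$. Since $\kappa$ need not have a limit as $r\to0$, we prove it only for sufficiently many $\lambda$.

\begin{lemma}\label{ell}
There are $c_0>0$ and $A_0\ge1/t_0$ such that every interval $[\Lambda,A_0\Lambda]$ with $\Lambda\ge A_0$ contains a number $\lambda$ with $|p_0(\lambda,0)|\ge c_0$.
\end{lemma}

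\begin{proof}
Write $a_0=a(0)\ge0$, $m(s)=m_0(\rho_0,s,0)$ and $q(\lambda)=q_0(t_0,\lambda,0)$. By Lemmas \ref{rot} and \ref{mom}, $|q(\lambda)|\le C(1+\lambda)^{a_0}$ for all $\lambda>0$.

Let $0<\sigma<t_0/2$. Deform $\cC_{t_0}$ into the path $\cC'$ made of $\cC_{\sigma/2}$ and two radial segments. On $\cC'$ we have $\re s\le\sigma/2$, and $\cC_{t_0}-\cC'$ winds once around $\sigma$. By Fubini's theorem and Cauchy's formula,
\[
\int_0^\infty e^{-\lambda\sigma}q(\lambda)\,d\lambda=\frac1{2\pi i}\int_{\cC'}\frac{m(s)}{\sigma-s}\,ds=m(\sigma)+\frac1{2\pi i}\int_{\cC_{t_0}}\frac{m(s)}{\sigma-s}\,ds .
\]
The last term is bounded by $C$. Since $b\ge c$ at real points, the region $|z'|<\sigma$ alone gives $m(\sigma)\ge c\sigma^{-1-a_0}$.

Suppose that $|q(\lambda)|<c_0\lambda^{a_0}$ on $[\Lambda,A_0\Lambda]$. Take $\sigma=A_0^{-1/2}\Lambda^{-1}$, split the integral at $\Lambda$ and $A_0\Lambda$, and multiply by $\sigma^{1+a_0}$. This gives
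\[
c\le CA_0^{-1/2}+c_0\Gamma(1+a_0)+C\int_{\sqrt{A_0}}^\infty e^{-x}x^{a_0}\,dx ,
\]
which is false if $c_0$ is small and $A_0$ is large.
\end{proof}

\subsection{An approximate inverse}\label{ss23}
Call $\lambda\ge1/t_0$ \emph{good} if $|p_0(\lambda,0)|\ge c_0$. By Lemma \ref{mom} and Cauchy's estimates, there is $\rho_1\in(0,\rho_0]$ such that the polydisc $|y|_\infty\le2\rho_1$ lies in $\cB$, and $|p_0(\lambda,y)|\ge c_0/2$ on it for every good $\lambda$.

Let $\cW$ be the Banach algebra of power series $g=\sum g_\beta y^\beta$ with norm $\|g\|_\cW=\sum|g_\beta|\rho_1^{|\beta|}$. A holomorphic function bounded by $1$ on the polydisc above has norm at most $2^d$. For a polynomial $\phi$ define the finite sum
\[
P_\lambda\phi(y)=\sum_\beta\frac{(-1)^{|\beta|}}{\beta!}\,p_\beta(\lambda,y)\,\partial^\beta\phi(y).
\]
The following lemma is an elementary substitute for the inversion of analytic symbols in \cite{BK}.

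\begin{lemma}\label{inv}
There is $\epsilon_0>0$ with the following property. If $\lambda$ is good, $0\le n\le\epsilon_0\lambda$ is an integer, and $g\in\cW$, then there is a polynomial $\phi$ of degree at most $n$ such that
\[
\|\phi\|_\cW\le\lambda^C\|g\|_\cW,\qquad\sup_{|y|_\infty\le\rho_1/2}\big|\lambda^{a(y)}P_\lambda\phi(y)-g(y)\big|\le\lambda^C2^{-n}\|g\|_\cW .
\]
\end{lemma}

\begin{proof}
Write $P_\lambda\phi=p_0\cdot(\phi+\mathcal R\phi)$. If $\deg\phi\le n$, then $\|\partial^\beta\phi\|_\cW\le(n/\rho_1)^{|\beta|}\|\phi\|_\cW$. Lemma \ref{mom} and the identity $\sum_{|\beta|=k}k!/\beta!=d^k$ give
\[
\|\mathcal R\phi\|_\cW\le C\sum_{k\ge1}\Big(\frac{Cdn}{\rho_1\lambda}\Big)^k\|\phi\|_\cW\le\frac12\|\phi\|_\cW
\]
for small $\epsilon_0$. Let $f=\lambda^{-a}g/p_0$, so that $\|f\|_\cW\le\lambda^C\|g\|_\cW$. Let $\Pi$ be the truncation of power series at degree $n$, which is a contraction on $\cW$. The equation $\phi+\Pi\mathcal R\phi=\Pi f$ has a polynomial solution of degree at most $n$, with $\|\phi\|_\cW\le2\|f\|_\cW$. The series
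\[
\phi+\mathcal R\phi-f=(1-\Pi)(\mathcal R\phi-f)
\]
has norm at most $2\|f\|_\cW$ and has only terms of degree greater than $n$. It is therefore bounded by $2^{-n}\|f\|_\cW$ for $|y|_\infty\le\rho_1/2$. Multiplying by $\lambda^ap_0$ finishes the proof.
\end{proof}

\section{Unique continuation in \texorpdfstring{$\R^d$}{Rd}}\label{sec3}

Here we prove Theorems \ref{thm1} and \ref{thm2}. After recalling two standard tools, we show that smallness crosses a sphere by a fixed distance, and then we iterate. We propagate only the low frequencies of $u$, so that each step loses a constant factor in the exponent. This way of reaching a single logarithm follows Laurent and L\'eautaud \cite{LL}, who used it for differential operators.

\subsection{Two standard tools}

\begin{lemma}\label{small}
Let $\mathcal O\subset\CC^n$ be open and connected, let $D_0\subset\mathcal O\cap\R^n$ be a real ball, and let $X\subset\mathcal O$ be compact. There are $C$ and $\vartheta\in(0,1)$ such that $\sup_X|f|\le C\|f\|_{L^1(D_0)}^\vartheta$ for every holomorphic $f$ with $|f|\le1$ in $\mathcal O$.
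\end{lemma}

When $X$ is a small real ball inside $D_0$, this is Vessella's inequality \cite{Ve}; see \cite[Theorem 4]{AEWZ}. One passes to a complex polydisc by the two-constants theorem in each variable, and then to any $X$ by a chain of three-circle inequalities.

For an integer $k\ge1$ and $A\ge1$, let
\[
\cT_{k,A}=\{\psi\in C^\infty(\R^d):|\partial^\beta\psi|\le(Ak)^{|\beta|}\text{ for }|\beta|\le k\}.
\]
By the Leibniz rule, $\cT_{k,A}\cdot\cT_{k,A'}\subset\cT_{k,A+A'}$. The second tool is the family of Ehrenpreis cutoffs; see \cite[Theorem 1.4.2]{Ho}.

\begin{lemma}\label{cut}
Let $X$ be a compact subset of an open set $O\subset\R^d$. There are $A$ and a bounded sequence $(\chi_k)$ in $C_c^\infty(O)$ such that $\chi_k\in\cT_{k,A}$, $0\le\chi_k\le1$, and $\chi_k=1$ on $X$.
\end{lemma}

\begin{proof}
For small $\eta$, convolve the indicator of the $3\eta$-neighborhood of $X$ with one mollifier of radius $\eta$ and $k$ mollifiers of radius $\eta/k$. Putting at most one derivative on each small mollifier gives $\chi_k\in\cT_{k,A}$. Putting all derivatives on the large one gives boundedness in $C_c^\infty(O)$.
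\end{proof}

\subsection{Crossing a sphere}

\begin{lemma}\label{cross}
There is a structural constant $\ell\in(0,r_0]$ with the following property. For every $x_*$ with $3r_0\le|x_*|\le R$ and every $A\ge1$, there is $C_*$ such that, if $k\ge1$ and
\[
\|v\|_w\le1,\qquad v=0\ \text{ in }B_{|x_*|},\qquad\varepsilon:=\|Lv\|_{L^1(B_{r_0})}\le e^{-C_*k},
\]
then $|\int v\psi|\le C_*e^{-k}$ for all $\psi\in\cT_{k,A}$ supported in $B_\ell(x_*)$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec2}. All constants other than $C_1$, $\vartheta$ and $C_*$ are structural.

\textbf{Step 1: integration over slices.} Let $h_0=\min\{\rho_1^2/4,t_0/4\}$ and
\[
Y=\{y\in\R^d:|y'|^2\le y_d<h_0\},\qquad v_1=(v\circ\Phi)1_Y,\qquad v_2=v\circ\Phi-v_1 .
\]
On $Y$ we have $|y'|\le\rho_1/2$ and $0\le y_d\le\rho_1/2$. Also $\|v_1\|_{L^1}\le C_0$ for some $C_0\ge1$. By Lemma \ref{coord}(a), $v_2$ vanishes on $\{|y|<\delta_0,\ y_d<h_0\}$.

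Let $D=\{x'\in\R^{d-1}:|x'|<2\rho_0\}$. Let $\phi$ be a polynomial of degree at most $n$, and put $M_\phi=\rho_1^{-n}\|\phi\|_\cW$. This number bounds the sum of the moduli of the coefficients of $\phi$, so
\begin{equation}\label{Mphi}
\sup_{|x|_\infty\le1}|\phi(x)|\le M_\phi,\qquad\sum_\beta\frac{\rho_0^{|\beta|}}{\beta!}|\partial^\beta\phi(y)|\le M_\phi\quad(y\in Y).
\end{equation}
For $0<\tau<t_0$, the set $\Phi(\overline D\times\{-\tau\})$ lies in $B_{|x_*|}$. Define
\[
G(\tau)=\int_D(Lv)(\Phi(x',-\tau))\,\phi(x',-\tau)\,dx'=G_1(\tau)+G_2(\tau),
\]
where $G_j$ is the contribution of $v_j$.

The set $\Phi(\overline D\times\{0\})$ is at distance at least $c$ from $\Phi(\supp v_2)$. By \eqref{anx}, there is $t_1\in(0,t_0/4]$ such that $G_2$ extends holomorphically to the disc $|\tau|<2t_1$, with $|G_2|\le CM_\phi$.

In $G_1$, substitute $(x',-\tau)=y-(z',s)$ and expand $\phi$ about $y$ in the region $|z'|<\rho_0$. We get
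\[
G_1(\tau)=\int_Yv_1(y)\,(Z_0+Z_1)(y_d+\tau,y)\,dy,
\]
where
\begin{align*}
Z_0(s,y)&=\sum_\beta\frac{(-1)^{|\beta|}}{\beta!}\,\partial^\beta\phi(y)\,m_\beta(\rho_0,s,y),\\
Z_1(s,y)&=\int_{z'\in y'-D,\ |z'|\ge\rho_0}J(y,(z',s))\,\phi(y-(z',s))\,dz' .
\end{align*}
By \eqref{lateral} and \eqref{Mphi}, $Z_1$ is holomorphic in $|s|<2t_0$ and bounded by $CM_\phi$. By Lemma \ref{rot} and \eqref{Mphi}, $Z_0$ is holomorphic in $S_{2t_0}$ and bounded by $CM_\phi|s|^{-1-a(y)}$. If $\tau\in S_{2t_1}$ and $0\le y_d<h_0$, then $y_d+\tau\in S_{t_0}$ and $|y_d+\tau|\ge|\tau|/2$. Hence $G$ extends holomorphically to $S_{2t_1}$, and $|G|\le CM_\phi$ on the part where $|\tau|>t_1/2$.

By \eqref{anx}, $Lv$ has a bounded holomorphic extension near each closed ball in $B_{|x_*|}$. Lemma \ref{small} therefore bounds $Lv$ on the compact set $\Phi(\overline D\times[-2t_1,-t_1])$ by a constant times a power of $\varepsilon$. This bounds $G$ on $(t_1,2t_1)$. Applying Lemma \ref{small} again, now to $G$, we obtain
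\begin{equation}\label{Gsmall}
|G|\le C_1\varepsilon^\vartheta M_\phi\quad\text{on }\cC_{t_1}.
\end{equation}
Here $C_1$ and $\vartheta>0$ may depend on $x_*$, but not on $v$, $n$ or $\phi$.

\textbf{Step 2: the contour integral.} Consider $\frac1{2\pi i}\int_{\cC_{t_1}}e^{\lambda\tau}G(\tau)\,d\tau$. In the terms containing $G_2$ and $Z_1$ we replace the arc by its chord. These terms are $O(e^{-\gamma t_1\lambda}M_\phi)$. For the remaining term,
\[
\int_{\cC_{t_1}}e^{\lambda\tau}Z_0(y_d+\tau,y)\,d\tau=e^{-\lambda y_d}\int_{y_d+\cC_{t_1}}e^{\lambda s}Z_0(s,y)\,ds .
\]
Join $y_d+t_1e^{\pm i\varphi}$ to $t_1e^{\pm i\varphi}$ horizontally, and continue radially to $t_0e^{\pm i\varphi}$. These paths lie in $S_{2t_0}$, and on them $|s|\ge t_1/2$ and $\re s\le y_d-\gamma t_1$. By Cauchy's theorem and \eqref{pq},
\[
\frac1{2\pi i}\int_{\cC_{t_1}}e^{\lambda\tau}Z_0(y_d+\tau,y)\,d\tau=e^{-\lambda y_d}\lambda^{a(y)}P_\lambda\phi(y)+O(e^{-\gamma t_1\lambda}M_\phi).
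\]
Assume from now on that $\lambda$ is good and that
\begin{equation}\label{need}
C_1\varepsilon^\vartheta\le e^{-2\lambda}.
\end{equation}
Since $t_1<1$, \eqref{Gsmall} then gives
\[
\Big|\int v_1e^{-\lambda y_d}\lambda^{a}P_\lambda\phi\,dy\Big|\le Ce^{-\gamma t_1\lambda}\rho_1^{-n}\|\phi\|_\cW .
\]
Choose $\epsilon_1\in(0,\epsilon_0]$ with $\epsilon_1\log(1/\rho_1)\le\gamma t_1/2$, and let $n=\lfloor\epsilon_1\lambda\rfloor$. Given $g\in\cW$, take $\phi$ from Lemma \ref{inv}. For $\lambda\ge C$ we find
\begin{equation}\label{lap}
\Big|\int v_1e^{-\lambda y_d}g\,dy\Big|\le\lambda^C\big(e^{-\gamma t_1\lambda/2}+2^{-n}\big)\|g\|_\cW\le e^{-2c_1\lambda}\|g\|_\cW
\end{equation}
with some $c_1\in(0,1/4]$.

\textbf{Step 3: removal of the weight.} We use the maximum principle argument behind Kashiwara's watermelon theorem; compare \cite{DKSU}. Let $\|g\|_\cW=1$ and
\[
F(\zeta)=\int v_1(y)e^{-\zeta y_d}g(y)\,dy .
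\]
This function is entire, and $|F|\le C_0$ for $\re\zeta\ge0$. Since $\|e^{-(\zeta-\lambda)y_d}\|_\cW\le e^{|\zeta-\lambda|}$, \eqref{lap} gives $|F|\le e^{-c_1\lambda}$ in the disc $|\zeta-\lambda|\le c_1\lambda$.

The function $h(\zeta)=\log|(\zeta+\lambda)/(\zeta-\lambda)|$ is bounded and harmonic in the right half-plane outside this disc. It vanishes on the imaginary axis and is at most $\log(3/c_1)$ on the circle. By the Phragm\'en--Lindel\"of principle,
\[
\log\frac{|F(\zeta)|}{C_0}\le-\frac{c_1\lambda\,h(\zeta)}{\log(3/c_1)}
\]
in that region. If $\re\zeta\ge0$ and $|\zeta|\le\lambda/2$, then
\[
h(\zeta)=-\frac12\log\Big(1-\frac{4\lambda\re\zeta}{|\zeta+\lambda|^2}\Big)\ge\frac{8\re\zeta}{9\lambda}.
\]
So there is $c_2\in(0,\min\{1/8,h_0\}]$ such that
\begin{equation}\label{F}
|F(\zeta)|\le C_0e^{-3c_2\re\zeta}\qquad\text{for }\re\zeta\ge0,\ |\zeta|\le\lambda/2 .
\end{equation}

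Now define
\[
\chi(\tau)=\sqrt{\frac\lambda{4\pi}}\int_{-\infty}^{c_2-\tau}e^{-\lambda x^2/4}\,dx=\frac1{2\pi i}\int_{\re\zeta=c_2\lambda}e^{\zeta(c_2-\tau)+\zeta^2/\lambda}\,\frac{d\zeta}\zeta ,
\]
where the second formula is Laplace inversion. We have $0\le\chi\le1$, and $1-\chi(\tau)\le e^{-c_2^2\lambda/16}$ for $\tau\le c_2/2$. On the line $\zeta=c_2\lambda+i\eta$,
\[
|F(\zeta)e^{c_2\zeta+\zeta^2/\lambda}|=|F(\zeta)|\,e^{2c_2^2\lambda-\eta^2/\lambda}\le C_0e^{-c_2^2\lambda}e^{-\eta^2/(4\lambda)} .
\]
For $|\eta|\le\lambda/4$ this follows from \eqref{F}. For $|\eta|>\lambda/4$ it follows from $|F|\le C_0$ and $3c_2^2\lambda\le3\eta^2/(4\lambda)$. Integrating along the line gives
\begin{equation}\label{noweight}
\Big|\int v_1(y)\chi(y_d)g(y)\,dy\Big|\le Ce^{-c_2^2\lambda}\|g\|_\cW,\qquad g\in\cW .
\end{equation}

\textbf{Step 4: conclusion.} Choose $\ell\le r_0$ so that $\Phi^{-1}(B_\ell(x_*))\subset B_{c_2/2}$. This choice is structural. Let $\psi$ be as in the statement. We may assume $k>d$, since smaller $k$ are covered by enlarging $C_*$. On the support of $\psi\circ\Phi$ we have $v_2=0$ and $y_d\le c_2/2$. By Fourier inversion,
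\[
\int v\psi=\frac1{(2\pi)^d}\int\widehat\psi(\xi)\Big(\int v_1(y)\chi(y_d)e^{i\xi\cdot\Phi(y)}\,dy\Big)d\xi+O(e^{-c_2^2\lambda/16}).
\]
The inner integral is at most $C_0$ in modulus. By \eqref{noweight} it is also at most $Ce^{C|\xi|-c_2^2\lambda}$. Moreover, $|\widehat\psi(\xi)|\le C\min\{1,(Ak/|\xi|_\infty)^k\}$. Splitting at $|\xi|_\infty=e^2Ak$, we obtain
\[
\Big|\int v\psi\Big|\le C(Ak)^d\big(e^{CAk-c_2^2\lambda}+e^{-2k}\big)+Ce^{-c_2^2\lambda/16}.
\]
Let $\Lambda$ be a large structural multiple of $Ak$, and take a good $\lambda\in[\Lambda,A_0\Lambda]$ from Lemma \ref{ell}. If $C_*$ is large, then $\varepsilon\le e^{-C_*k}$ implies \eqref{need}, and the right-hand side above is at most $C_*e^{-k}$.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{lemma}\label{glob}
Let $r_0>0$, $R\ge4r_0$ and $A\ge1$. There is $C$ such that, if $k\ge1$ and
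\[
\|u\|_w\le1,\qquad u=0\ \text{ in }B_{4r_0},\qquad\|Lu\|_{L^1(B_{r_0})}\le e^{-Ck},
\]
then $|\int u\psi|\le Ce^{-k}$ for all $\psi\in\cT_{k,A}$ supported in $B_R$.
\end{lemma}

\begin{proof}
Let $\mathbf P(R_1)$ be the assertion of the lemma, for all $A$, with $B_{R_1}$ in place of $B_R$. The assertion $\mathbf P(4r_0)$ is trivial. It suffices to show that $\mathbf P(R_1)$ implies $\mathbf P(R_1+\ell/4)$ for $4r_0\le R_1\le R$.

Put $R_2=R_1-\ell/4$. Take cutoffs $\chi_j\in\cT_{j,A_1}$ that are supported in $\{2r_0<|y|<R_1\}$ and equal to $1$ on $\{3r_0\le|y|\le R_2\}$. Then $v=(1-\chi_j)u$ vanishes in $B_{R_2}$, and $\|v\|_w\le1$. For $x\in B_{r_0}$, \eqref{any} shows that $M^{-1}\chi_jK(x,\cdot)\in\cT_{j,A_1+M}$. Applying $\mathbf P(R_1)$ to these functions, we find $C_2$ such that
\begin{equation}\label{Lv}
\|Lu\|_{L^1(B_{r_0})}\le e^{-C_2j}\quad\Longrightarrow\quad\|Lv\|_{L^1(B_{r_0})}\le C_2e^{-j}.
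\end{equation}

Let $\psi\in\cT_{k,A}$ be supported in $B_{R_1+\ell/4}$. Cover the shell $R_2\le|y|\le R_2+\ell/2$ by finitely many balls $B_{3\ell/4}(x_i)$ with $|x_i|=R_2$. Lemma \ref{cut} gives cutoffs $\zeta_i$ of order $k$ that equal $1$ on these balls and are supported in $B_\ell(x_i)$. The functions
\[
\psi_i=\psi\,\zeta_i\prod_{i'<i}(1-\zeta_{i'})
\]
belong to $\cT_{k,A_2}$ with $A_2$ independent of $j$ and $k$, and $v\psi=\sum_iv\psi_i$.

Let $C_*$ be the largest of the constants in Lemma \ref{cross} for the points $x_i$ and the number $A_2$. Fix an integer $n_0\ge1$ with $C_2e^{-n_0k}\le e^{-C_*k}$ for all $k\ge1$, and take $j=n_0k$. If $\|Lu\|_{L^1(B_{r_0})}\le e^{-Ck}$ with $C$ large, then \eqref{Lv} and Lemma \ref{cross} give $|\int v\psi|\le Ce^{-k}$. The function $\chi_j\psi$ belongs to $\cT_{k,A+n_0A_1}$ and is supported in $B_{R_1}$. So $\mathbf P(R_1)$ also gives $|\int u\chi_j\psi|\le Ce^{-k}$ for large $C$. Since $u=v+\chi_ju$, this proves $\mathbf P(R_1+\ell/4)$.
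\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $u$ vanish in $\omega$, with $\|u\|_w<\infty$, and let $B\Subset\omega$. By \eqref{anx}, admissibility is preserved by translations, so we may assume that $B_{4r_0}\subset B$. Choose $\zeta\in C_c^\infty(B)$ equal to $1$ on $B_{r_0}$. Again by \eqref{anx},
\[
\|Lu\|_{L^2(B_{r_0})}^2\le\|\zeta Lu\|_{H^{-m}}\|\zeta Lu\|_{H^m}\le C\|Lu\|_{H^{-m}(B)}\|u\|_w .
\]
Let $\chi_k\in\cT_{k,A}$ be the cutoffs of Lemma \ref{cut} for $\overline U\subset U'$. For $|\xi|\le k$ we have $\chi_ke^{-i\xi\cdot y}\in\cT_{k,A+1}$. If $\|Lu\|_{H^{-m}(B)}\le e^{-Ck}\|u\|_w$ with $C$ large, we apply Lemma \ref{glob} to $u/\|u\|_w$. Otherwise we use $|\widehat{\chi_ku}|\le C\|u\|_w$. In both cases,
\begin{equation}\label{low}
\sup_{|\xi|\le k}|\widehat{\chi_ku}(\xi)|\le e^{Ck}\|Lu\|_{H^{-m}(B)}+Ce^{-k}\|u\|_w .
\end{equation}

Suppose that $Lu=0$ in $\omega$. Then $\widehat{\chi_ku}\to0$ pointwise and boundedly, so $\chi_ku\to0$ as distributions. Hence $u=0$ in $U$. Since $U$ is arbitrary, Theorem \ref{thm1} follows.

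In general, Plancherel's theorem gives
\[
\|u\|_{H^{\sigma_0}(U)}\le\|\chi_ku\|_{H^{\sigma_0}}\le Ck^{d/2+|\sigma_0|}\sup_{|\xi|\le k}|\widehat{\chi_ku}|+k^{\sigma_0-\sigma_1}\|\chi_ku\|_{H^{\sigma_1}} .
\]
The last norm is at most $C\|u\|_{H^{\sigma_1}(U')}$, because $(\chi_k)$ is bounded in $C_c^\infty(U')$. With \eqref{low} and $k=\lceil\mu\rceil$ we obtain \eqref{stab}. For \eqref{log}, take $\mu=|\log\varepsilon|/(2C)$ if this number is at least $1$. Otherwise \eqref{log} follows from $E\le1$.
\end{proof}

\section{Sharpness of the assumptions and of the estimate}\label{sec4}

This section proves the three parts of Theorem \ref{thm3}.

\begin{proof}[Proof of (a)]
Let $\mathcal G(|z|)$ be the positive fundamental solution of $1-\Delta$ that decays at infinity. In terms of the Macdonald function, $\mathcal G(r)=(2\pi)^{-d/2}r^{1-d/2}K_{d/2-1}(r)$. It is holomorphic for $\re r>0$, and $|\mathcal G(r)|\le C|r|^{1-d}e^{-c|r|}$ in each sector $|\arg r|\le\varphi_0<\pi/2$. Define
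\[
K(x,y)=\mathcal K(|x-y|),\qquad\mathcal K(r)=\sum_{j\ge0}2^{j(d+\alpha)}\mathcal G(2^jr).
\]
In each such sector,
\[
|r^{d+\alpha}\mathcal K(r)|\le C\sum_{j\ge0}(2^j|r|)^{1+\alpha}e^{-c2^j|r|}\le C .
\]
For $0<r\le1$, the term with $1\le2^jr<2$ gives $r^{d+\alpha}\mathcal K(r)\ge c$. Since $K(x,x+r\theta)=\mathcal K(r\sqrt{\theta\cdot\theta})$, the kernel has the stated properties with $w=(1+|y|)^{-d-\alpha}$.

Take a nonzero $\phi\in C_c^\infty(B_1)$ with $|\widehat\phi(\xi)|\le Ce^{-|\xi|^{1/2}}$, for instance of Gevrey order $3/2$. We have
\[
\prod_{j\ge0}(1+4^{-j}|\xi|^2)\le Ce^{C\log^2(2+|\xi|)} .
\]
Hence the product $u=\prod_{j\ge0}(1-4^{-j}\Delta)\phi$ converges in $C_c^\infty(B_1)$, and $u\ne0$. Omitting the $j$-th factor gives $u_j\in C_c^\infty(B_1)$ with $(1-4^{-j}\Delta)u_j=u$, that is, $u_j=2^{jd}\mathcal G(2^j|\cdot|)*u$. For $|x|>1$ we conclude that $Lu(x)=\sum_j2^{j\alpha}u_j(x)=0$.
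\end{proof}

\begin{proof}[Proof of (b)]
Choose a smooth positive even $\kappa_0$ with $\kappa_0(\theta)=|\theta_d|^{-d-\alpha}$ for $|\theta_d|\ge1/2$. Let $u=\partial_1\phi$ with $0\ne\phi\in C_c^\infty(B_1)$. For $x\in B_1(10e_d)$ and $y\in B_1$ the kernel equals $|x_d-y_d|^{-d-\alpha}$, which does not depend on $y_1$. So $u=Lu=0$ in $B_1(10e_d)$.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\chi_k$ be the cutoffs of Lemma \ref{cut} for a closed ball in $U\setminus\overline\omega$. By \eqref{any}, there are $M$ and $A$ such that $M^{-1}\chi_kK(x,\cdot)\in\cT_{k,A}$ for all $x\in B$. Put $u_k=\chi_ke^{3iAky_1}$. Integrating by parts $k$ times gives $|Lu_k|\le C3^{-k}$ in $B$. Since $(\chi_k)$ is bounded in $C_c^\infty(U)$ and bounded below in $L^2$,
\[
\|u_k\|_{H^{\sigma_0}(U)}\ge ck^{\sigma_0},\qquad\|u_k\|_{H^{\sigma_1}(U')}+\|u_k\|_w\le Ck^{\sigma_1}.
\]
The assumed inequality becomes
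\[
ck^{\sigma_0}\le C\Theta(\mu)3^{-k}+C(k/\mu)^{\sigma_1-\sigma_0}k^{\sigma_0}.
\]
Taking $k=\lfloor c'\mu\rfloor$ with $c'$ small gives the lower bound for $\Theta$. The functions $u_k/(Ck^{\sigma_1})$, with $\varepsilon=C3^{-k}$, show that the exponent in \eqref{log} is optimal.
\end{proof}

\section{Corollaries on elliptic and parabolic equations}\label{sec5}

We close with three applications. In this section $\alpha\in(0,2)$ is constant, and $K$ is an admissible kernel with
\[
K(x,y)=K(y,x),\qquad c\le|x-y|^{d+\alpha}K(x,y)\le C .
\]
Let $\Omega\subset\R^d$ be any bounded open set, and let $\widetilde H$ be the closure of $C_c^\infty(\Omega)$ in $H^{\alpha/2}(\R^d)$. We define $L$ by $\langle Lu,\phi\rangle=-\cE(u,\phi)$, where
\[
\cE(u,\phi)=\frac12\iint(u(x)-u(y))(\phi(x)-\phi(y))K(x,y)\,dx\,dy .
\]
This agrees with \eqref{L} away from the support of $u$. For real $q\in L^\infty(\Omega)$, let $\cE_q(u,\phi)=\cE(u,\phi)+\int_\Omega qu\phi$, and let $\mathcal A_q$ be the self-adjoint operator in $L^2(\Omega)$ given by this form on $\widetilde H$. We first remove the requirement that the function vanish in $\omega$.

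\begin{lemma}\label{obs}
Let $\omega$ be a nonempty open set. If $f\in\widetilde H$, $Lf\in L^2(\omega)$ and $\mu\ge1$, then
\[
\|f\|_{L^2}\le e^{C\mu}\big(\|f\|_{L^2(\omega)}+\|Lf\|_{L^2(\omega)}\big)+C\mu^{-\alpha/2}\|f\|_{H^{\alpha/2}},
\]
where $C$ is independent of $f$ and $\mu$.
\end{lemma}

\begin{proof}
Choose a ball $B\Subset\omega$ and $\zeta\in C_c^\infty(\omega)$ equal to $1$ near $\overline B$. By Condition (2), $\kappa$ is locally Lipschitz in $x$, uniformly for small $r$. With the symmetry of $K$, this gives
\[
|K(x,x+z)-K(x,x-z)|=|K(x,x+z)-K(x-z,x)|\le C|z|^{1-d-\alpha}
\]
for $x\in\supp\zeta$ and small $z$. By Taylor's formula, for $\phi\in C_c^\infty(B)$ the integrals $\int_{|z|>\eta}(\phi(x+z)-\phi(x))K(x,x+z)\,dz$ are bounded by $C\|\phi\|_{C^2}$ on $\supp\zeta$, uniformly in $\eta$. Hence $|\cE(\zeta f,\phi)|\le C\|f\|_{L^2(\omega)}\|\phi\|_{C^2}$. For an integer $m>2+d/2$ it follows that
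\[
\|L((1-\zeta)f)\|_{H^{-m}(B)}\le C\big(\|Lf\|_{L^2(\omega)}+\|f\|_{L^2(\omega)}\big).
\]
Now apply \eqref{stab} to $(1-\zeta)f$, with $U\supset\overline\Omega$, $\sigma_0=0$ and $\sigma_1=\alpha/2$.
\end{proof}

The first corollary applies in particular to Dirichlet eigenfunctions.

\begin{corollary}
Let $\omega\subset\Omega$ be nonempty and open. If $V\in L^\infty(\Omega;\CC)$ and $u\in\widetilde H$ solves $Lu=Vu$ in $\Omega$, then
\[
\|u\|_{L^2(\Omega)}\le\exp\big(C(1+\|V\|_\infty)^{1/\alpha}\big)\|u\|_{L^2(\omega)},
\]
where $C$ is independent of $u$ and $V$.
\end{corollary}

\begin{proof}
Testing with $\bar u$ gives $\|u\|_{H^{\alpha/2}}^2\le C(1+\|V\|_\infty)\|u\|_{L^2}^2$. In Lemma \ref{obs}, take $\mu$ to be a large multiple of $(1+\|V\|_\infty)^{1/\alpha}$ and absorb the last term.
\end{proof}

Next, suppose that $0$ is not an eigenvalue of $\mathcal A_q$. For $f\in C_c^\infty(\R^d\setminus\overline\Omega)$, let $u_f^q\in f+\widetilde H$ be the solution of $Lu=qu$ in $\Omega$. Given Theorem \ref{thm1}, the proof of the next result is that of \cite{GSU}.

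\begin{corollary}
Let $W_1,W_2\subset\R^d\setminus\overline\Omega$ be nonempty open sets, and let $q,q_1,q_2$ be potentials as above.

(a) The functions $u_f^q|_\Omega$ with $f\in C_c^\infty(W_1)$ are dense in $L^2(\Omega)$.

(b) If $Lu_f^{q_1}=Lu_f^{q_2}$ in $W_2$ for all $f\in C_c^\infty(W_1)$, then $q_1=q_2$.
\end{corollary}

\begin{proof}
Let $h\in L^2(\Omega)$ and $\phi=\mathcal A_q^{-1}h$. Then
\[
\int_\Omega hu_f^q=\cE_q(\phi,u_f^q-f)=\langle L\phi,f\rangle .
\]
If this vanishes for all $f\in C_c^\infty(W_1)$, then $\phi=L\phi=0$ in $W_1$. Theorem \ref{thm1} gives $\phi=0$, so $h=0$. This proves (a). In (b), for $g\in C_c^\infty(W_2)$ the equations give
\[
0=\cE(u_f^{q_1}-u_f^{q_2},g)=\cE_{q_1}(u_f^{q_1},u_g^{q_2})-\cE_{q_2}(u_f^{q_1},u_g^{q_2})=\int_\Omega(q_1-q_2)\,u_f^{q_1}u_g^{q_2}.
\]
Applying (a) to both factors, we get $q_1=q_2$.
\end{proof}

The last corollary concerns control. For the fractional Laplacian, the survey \cite{BWZ} records null controllability on an interval, and in higher dimensions with controls in a neighborhood of the boundary. The point here is that the kernel may be anisotropic and variable, and that $\partial\Omega$ needs no regularity. As in the method of Lebeau and Robbiano \cite{LR}, the dissipation must beat the cost of observation, so the sharp factor $e^{C\mu}$ is needed to reach every $\alpha>1$.

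\begin{corollary}
Let $\alpha\in(1,2)$, let $q\in L^\infty(\Omega)$ be real, and let $\omega\subset\Omega$ be nonempty and open. There is $C$ such that, for $0<T\le1$, $u_0\in L^2(\Omega)$ and $u(t)=e^{-t\mathcal A_q}u_0$,
\begin{equation}\label{final}
\|u(T)\|_{L^2(\Omega)}\le\exp\big(CT^{-1/(\alpha-1)}\big)\|u\|_{L^2((0,T)\times\omega)} .
\end{equation}
Consequently, the equation $\partial_ty+\mathcal A_qy=1_\omega h$ is null controllable in every positive time, with $h\in L^2$.
\end{corollary}

\begin{proof}
Adding a constant to $q$, we may assume $q\ge1$. Let $u_0\ne0$, let $\|\cdot\|$ be the norm of $L^2(\Omega)$, and put
\[
I=\|u\|_{L^2((0,T)\times\omega)},\qquad\cN(t)=\frac{\|\mathcal A_q^{1/2}u(t)\|^2}{\|u(t)\|^2}\ge1 .
\]
Fix $t\in(0,T/2]$ and let $\tau=T/(4\cN(t))$. With a fixed probability density $\eta\in C_c^\infty(0,1)$, define
\[
f=\int_0^1\eta(s)\,u(t+\tau s)\,ds .
\]
The spectral theorem and the inequality $(1-e^{-x})^2\le x$ give
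\[
\|f-u(t)\|\le\tfrac12\|u(t)\|,\qquad\|f\|_{H^{\alpha/2}}\le C\cN(t)^{1/2}\|u(t)\| .
\]
Integration by parts gives $\mathcal A_qf=\tau^{-1}\int_0^1\eta'(s)u(t+\tau s)\,ds$. Since $Lf=qf-\mathcal A_qf$ in $\Omega$, we have $\|f\|_{L^2(\omega)}+\|Lf\|_{L^2(\omega)}\le C\tau^{-2}I$. Lemma \ref{obs}, with $\mu$ a large multiple of $\cN(t)^{1/\alpha}$, now yields
\[
\|u(t)\|\le T^{-2}\exp\big(C_3\cN(t)^{1/\alpha}\big)I .
\]
In particular $I>0$. The function $z(t)=\log(T^2\|u(t)\|/I)$ satisfies $z'=-\cN$ and $z\le C_3\cN^{1/\alpha}$ on $(0,T/2]$. If $z(T/2)>0$, then $z>0$ on this interval, and $(z^{1-\alpha})'\ge(\alpha-1)C_3^{-\alpha}$ there. So in every case $z(T/2)\le CT^{-1/(\alpha-1)}$. Since $\|u(T)\|\le\|u(T/2)\|$, this proves \eqref{final}. Null controllability follows by the standard duality between observability and control.
\end{proof}

\end{document}
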